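\documentclass[10pt, leqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hGa}{\widehat{\mathbb{G}}_a}
\newcommand{\hGm}{\widehat{\mathbb{G}}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
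\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}

\title{Algebraicity of finitely generated compact $R$-analytic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a pro-$p$ domain of characteristic $p$. We prove that every finitely generated compact $R$-analytic group is virtually a central quotient of an $R$-linear group, and that the finitely presented ones are $R$-linear. Over $\F_q[[t]]$, the covering group is a compact open subgroup of a perfect algebraic group.
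\end{abstract}

\maketitle

\section{Introduction}

Compact $p$-adic analytic groups are well understood thanks to Lazard \cite{La}. Such a group is finitely presented, it is governed by its Lie algebra, and Ado's Theorem turns it into a closed subgroup of some $\GL_n(\Z_p)$.

Analytic groups can be defined over any pro-$p$ domain $R$, that is, over any infinite complete Noetherian local domain with finite residue field of characteristic $p$. They were studied by Lubotzky and Shalev \cite{LS}, in \cite[Chapter 13]{DDMS}, and by Jaikin-Zapirain and Klopsch \cite{JK}. For $R=\F_q[[t]]$ they are the Lie groups over the local field $\F_q((t))$. The natural examples come from algebraic groups, and a basic problem is to determine how far a general group can be from these examples. In particular, Lubotzky and Shalev asked about linearity \cite[Question 2, p.~311]{LS}. We call a profinite group \emph{$R$-linear} if it is isomorphic to a closed subgroup of some $\GL_n(R)$.

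In characteristic zero, Camina and du Sautoy \cite{CdS} proved the linearity of $\Z_p[[t]]$-perfect groups, and Jaikin-Zapirain \cite{Ja06} showed that finitely generated compact $R$-analytic groups are $R$-linear. Casals-Ruiz and Zozaya \cite{CZ} then obtained linearity over a field without assuming finite generation. These results depend on the exponential map, which does not exist in characteristic $p$.

What survives in characteristic $p$ is the action by conjugation on jets of functions. It shows that an $R$-standard group is linear modulo its centre, and it gives the linearity of just infinite $R$-analytic groups \cite{Ja02}. The counterpart for formal groups goes back to Dieudonn\'e \cite{Di}. This action carries no information about the centre, and the difficulty is to understand central extensions defined by arbitrary power series.

We show that, for finitely generated groups, these extensions are all dominated by algebraic ones.

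\begin{theorem}\label{main}
Let $R$ be a pro-$p$ domain of characteristic $p$, and let $G$ be a finitely generated compact $R$-analytic group.
\begin{itemize}
\item[(i)] Some open subgroup of $G$ is the quotient of a finitely generated $R$-linear pro-$p$ group by a closed central subgroup of finite exponent.
\item[(ii)] If $G$ is finitely presented, then $G$ is $R$-linear.
\end{itemize}
\end{theorem}

Together with \cite{Ja06}, part (ii) extends Lazard's linearity theorem to the finitely presented compact analytic groups over every pro-$p$ domain.

Over a local field we obtain a description of all the finitely generated groups. A linear algebraic group is \emph{perfect} if it is smooth, connected and equal to its derived subgroup. It is \emph{centrally closed} if, in addition, it has no non-trivial perfect central extension. Simply connected semisimple groups are examples, but in general a centrally closed group has a unipotent radical and may have a centre of positive dimension.

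\begin{theorem}\label{local}
Let $K=\F_q((t))$ and let $G$ be a compact $\F_q[[t]]$-analytic group. Then $G$ is finitely generated if and only if there are a centrally closed algebraic group $\bG$ over $K$, a compact open subgroup $\Omega\le \bG(K)$, and an analytic homomorphism $\Omega\to G$ with open image and central kernel.

If $G$ is finitely presented, then an open subgroup of $G$ is isomorphic, as a topological group, to a compact open subgroup of $\bG(K)$.
\end{theorem}

Both results come from the following theorem. It takes the place of the classical fact that a perfect Lie algebra in characteristic zero is the Lie algebra of an algebraic group. We write $\wh\bG$ for the completion of $\bG$ at the identity.

\begin{theorem}\label{formal}
Let $E$ be a perfect formal group over a field $K$ of characteristic $p$. There are a centrally closed algebraic group $\bG$ over $K$ and a surjective homomorphism $\pi\colon\wh\bG\to E$ with central kernel. The pair $(\bG,\pi)$ is unique up to a unique isomorphism. If $K$ is a complete discretely valued field and the group law of $E$ is convergent, then $\pi$ is convergent.
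\end{theorem}

There is no restriction on $p$, and $K$ need not be perfect. The kernel of $\pi$ is the exact obstruction to the existence of a faithful representation of $E$ (Corollary \ref{criterion}), and this obstruction does occur (Remark \ref{example}). We make no claim that every finitely generated group is linear.

The proof has two main steps. First, every perfect algebraic group has a centrally closed cover (Subsection \ref{covers}). Covers with \'etale kernel, or with kernel having no unipotent part, were studied in \cite{Ta} and \cite{CP}. Here we must also bound unipotent kernels. Second, the completion of a centrally closed group has no non-trivial perfect \emph{formal} central extension (Subsection \ref{splitting}). For this we restrict an extension to a Borel subgroup and pull it back to a group of polynomial loops. There, loop rotation decomposes a formal cocycle into polynomial ones, and a finiteness property of Frobenius shows that finitely many polynomial cocycles suffice. Along the way we adapt Chevalley's argument for the algebraicity of derived Lie algebras and Steinberg's computation of central extensions \cite{St}.

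\section{Proofs of the theorems}

\subsection{Notation and conventions}

All fields have characteristic $p$, and $k$ denotes an algebraically closed field. Generation and presentation of profinite groups are meant topologically. We put $[x,y]=xyx^{-1}y^{-1}$.

Algebraic groups are affine group schemes of finite type. They are written in boldface, and their Lie algebras in gothic. Subgroups, kernels and centrality are understood scheme-theoretically. Cohomology of algebraic groups is rational cohomology, as in \cite{Jan}.

A \emph{formal group scheme} over $K$ is a group object $P=\Spf\cO_P$, where $\cO_P$ is a complete Noetherian local $K$-algebra with residue field $K$. We compute with its points in finite local $K$-algebras. It is \emph{smooth}, or simply a \emph{formal group}, if $\cO_P$ is a power series ring. This is equivalent to being geometrically reduced. We use the following standard facts \cite{Di, SGA}.
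\begin{itemize}
\item Quotients by normal subgroups exist, dimension is additive, and completion of algebraic groups is exact.
\item Every homomorphism is a surjection followed by a closed immersion. Here \emph{surjective} means faithfully flat or, equivalently, injective on coordinate rings.
\item A quotient of a formal group is a formal group. A surjection of formal groups has smooth kernel if and only if it is surjective on Lie algebras.
\end{itemize}

A \emph{central extension} $q\colon P\to Q$, formal or algebraic, is a surjection with central kernel. The conjugation action of $P$ on itself then factors through $Q$, and the commutator map of $P$ factors through a morphism
\[
\kappa\colon Q\times Q\to P .
\]
Differentiating $\kappa(g,h)$ at $h=1$ lifts $(\Ad g-1)X$ to $\Lie P$ for every $X\in\Lie Q$. Hence
\begin{equation}\label{trivialcoker}
Q \text{ acts trivially on } \Lie Q/dq(\Lie P).
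\end{equation}

We often argue \emph{by density}. If a formal subgroup $P$ is Zariski dense in $\bG$, then a vector or subspace of a rational $\bG$-module that is fixed by $P$ is fixed by $\bG$, since stabilizers are closed. This applies to $P=\wh\bG$ when $\bG$ is smooth and connected. It also applies to actions on a complete local ring $(\cO,\fn)$, through the finite-dimensional modules $\cO/\fn^n$.

\subsection{Reduction to \texorpdfstring{$R$}{R}-standard groups}\label{standard}

Let $(R,\fm)$ be a pro-$p$ domain of characteristic $p$. All we use about a compact $R$-analytic group is that it has an open \emph{$R$-standard} subgroup $S$ \cite[Theorem 13.20]{DDMS}. This is a pro-$p$ group whose underlying space is the set of $d$-tuples with entries in a fixed power of $\fm$, and whose multiplication is a formal group law over $R$. Finite generation and finite presentation pass to open subgroups. By induction of representations, $R$-linearity passes from an open subgroup to the whole group. So we may work with $S$.

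Choose a discrete valuation ring of the fraction field of $R$ that dominates $R$ \cite[7.1.7]{EGA}. Let $\cO_K$ be its completion, with fraction field $K$, valuation $v$ and uniformizer $\varpi$. The map $R\to\cO_K$ is continuous and injective, so $S$ is a compact subset of $K^d$. If $R$ has Krull dimension one, then $K$ is a local field and $S$ is open in $K^d$. The group law of $S$ defines a formal group $E$ over $K$, which we call the \emph{formal group of $S$}.

A power series over $K$ is \emph{convergent} if it converges near the origin. A \emph{convergent formal group} is a formal group with coordinates in which the law is convergent. Examples are $E$, and the completion of any smooth algebraic group with regular functions as coordinates. An identity between convergent series holds at all $K$-points close to the origin.

\begin{lemma}\label{Rlinear}
The closure $\Gamma$ of a finitely generated subgroup of $1+\varpi\Mat_n(\cO_K)$ is an $R$-linear pro-$p$ group.
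\end{lemma}

\begin{proof}
Let $g_1,\dots,g_m$ be generators. Sending variables to the entries of the $g_i-1$ defines a homomorphism $\F_p[[Y_1,\dots,Y_{mn^2}]]\to\cO_K$. If its image is $R'$, then $\Gamma$ is a closed pro-$p$ subgroup of $\GL_n(R')$. We may assume $\Gamma\neq1$, so that $R'$ is a pro-$p$ domain.

If $R'$ has Krull dimension one, it is a finite free module over a copy of $\F_p[[t]]$, and $\F_p[[t]]$ embeds in $R$. This case always holds when $R$ has Krull dimension one. Otherwise both rings have Krull dimension at least two. We then apply \cite[Theorem 2.1(3)]{Ja06}: a finitely generated pro-$p$ group that is linear over one pro-$p$ domain of characteristic $p$ and Krull dimension at least two is linear over all of them.
\end{proof}

\subsection{Formal subgroups of algebraic groups}

Let $P$ be a formal group over any field $K$. Let $w\colon X\to P$ be a morphism, where $X$ is the formal spectrum of a power series ring. Put
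\[
w_n(x_1,\dots,x_{2n})=w(x_1)w(x_2)^{-1}\cdots w(x_{2n-1})w(x_{2n})^{-1}.
\]
The kernels of the maps $w_n^*$ form a descending chain of primes of $\cO_P$, so they stabilize. The limit defines the smallest closed subgroup $\langle w\rangle$ through which $w$ factors. Its coordinate ring embeds in a power series ring, and injectivity is preserved by completed tensor products over $K$. Thus $\langle w\rangle$ is smooth and its formation commutes with field extensions. The commutator map generates the derived subgroup $[P,P]$, and $P$ is \emph{perfect} if $[P,P]=P$.

The next lemma is classical; compare \cite{Di}.

\begin{lemma}\label{chevalley}
Let $\bG$ be a smooth algebraic group over $K$.
\begin{itemize}
\item[(i)] Let $w\colon X\to\bG$ be a morphism from a smooth connected variety, and let $x\in X(K)$ satisfy $w(x)=1$. If the image of $w$ generates $\bH$, then the completion of $w$ at $x$ generates $\wh\bH$.
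\item[(ii)] Every perfect formal subgroup $P\le\wh\bG$ is the completion of a perfect algebraic subgroup.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For large $n$, the map $w_n\colon X^{2n}\to\bH$ is dominant. By Zariski's Subspace Theorem \cite[(10.6)]{Ab}, a dominant morphism of smooth varieties is injective on the completed local rings at a rational point and its image.

(ii) Let $\bP$ be the Zariski closure of $P$. It is smooth and connected, since $K[\bP]$ embeds in $\cO_P$. By density $\bP$ normalizes $P$, and so it acts on $\wh\bP/P$. The subgroup $P$ acts trivially, hence so does $\bP$. Therefore $\wh\bP/P$ is commutative, and
\[
P=[P,P]\le[\wh\bP,\wh\bP]\le P .
\]
By (i), $P$ is the completion of $[\bP,\bP]$. Since $P$ is dense, $\bP=[\bP,\bP]$.
\end{proof}

\subsection{Cohomology of soluble groups}

In this subsection we work over $k$. Let $\bG$ be smooth and connected, let $\bB$ be a Borel subgroup, and let $V$ be a rational $\bG$-module. Then restriction is an isomorphism
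\begin{equation}\label{kempf}
H^i(\bG,V)\cong H^i(\bB,V)\qquad(i\ge0).
\end{equation}
This follows from Kempf's vanishing of $H^i(\bG/\bB,\cO)$ for $i>0$; see \cite[Theorem 2.1]{CPSK}. It does not require $\bG$ to be reductive, because $\bG/\bB$ is a flag variety in any case.

Let $\bB=\bT\ltimes\bU$ be any smooth connected soluble group, with $\bT$ a torus and $\bU$ unipotent. Its tori generate a normal subgroup $\bB_t$, and $\bB/\bB_t$ is unipotent. Hence $\bB=\bB_t$ if and only if $H^1(\bB,k)=\Hom(\bB,\Ga)$ vanishes. By \eqref{kempf}, the Borel subgroups of a perfect group are generated by tori.

The groups $H^i(\bB,k)=H^i(\bU,k)^{\bT}$ are computed by $\bT$-invariant polynomial cochains on $\bU$. Raising cochains to the $p$-th power defines a semilinear operator $F$ on them.

\begin{lemma}\label{finite}
Suppose that $\bB$ is generated by tori. Then
\begin{itemize}
\item[(i)] $H^1(\bB,V)$ is finite-dimensional for every finite-dimensional module $V$;
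\item[(ii)] $H^2(\bB,k)/FH^2(\bB,k)$ is finite-dimensional.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume that $V$ is a character. Then $H^1(\bB,V)$ is a weight space of $\Hom(\bU,\Ga)$. The largest commutative quotient of $\bU$ of exponent $p$ is a vector group, so $\Hom(\bU,\Ga)$ is generated over $k[F]$ by finitely many weight vectors. Their weights are non-zero, because $\Hom(\bB,\Ga)=0$. As $F$ multiplies weights by $p$, every weight space is finite-dimensional.

(ii) Let $\bU_1$ be the Frobenius kernel of $\bU$. Since $k[\bU/\bU_1]=k[\bU]^p$, the image of inflation from $H^2(\bB/\bU_1,k)$ is exactly $FH^2(\bB,k)$. By the Lyndon--Hochschild--Serre spectral sequence \cite[I.6.6]{Jan}, the cokernel has dimension at most
\[
\dim H^1\bigl(\bB/\bU_1,H^1(\bU_1,k)\bigr)+\dim H^2(\bU_1,k).
\]
The cohomology groups of the finite group scheme $\bU_1$ are finite-dimensional, and (i) applies to $\bB/\bU_1$.
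\end{proof}

\subsection{Centrally closed groups}\label{covers}

A \emph{cover} is a central extension $\bG'\to\bG$ of perfect algebraic groups. So $\bG$ is centrally closed when all its covers are isomorphisms. Note that if a smooth connected group is a central extension of a perfect group $\bG$, then its derived subgroup is a cover of $\bG$. We write $[\bG,\fg]$ for the smallest submodule of $\fg$ with trivial quotient.

\begin{lemma}\label{towers}
\leavevmode
\begin{itemize}
\item[(i)] A composition of covers is a cover.
\item[(ii)] In a tower of covers $\cdots\to\bG_2\to\bG_1\to\bH$ of bounded dimension, all but finitely many maps are isomorphisms.
\item[(iii)] If $\bG$ is perfect over $k$ and $[\bG,\fg]\ne\fg$, then $\bG$ has a non-trivial cover of the same dimension.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $m$ be an $A$-point of the kernel of $\bG''\to\bG'\to\bG$, where $A$ is a $K$-algebra. Then $g\mapsto[m,g]$ is a homomorphism from $\bG''_A$ to its centre, so it kills all products of commutators. A long enough product of commutators is a schematically dominant map to $\bG''$, and it stays so over $A$. Hence $m$ is central.

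(ii) Let $n$ bound the dimensions. The product of $n$ commutators is a dominant map $\bG_i^{2n}\to\bG_i$, and by (i) it factors through $\bH^{2n}$. So the function fields $K(\bG_i)$ form an ascending chain inside $K(\bH^{2n})$. Subextensions of a finitely generated field extension are finitely generated, so the chain stabilizes. A birational homomorphism of smooth connected groups is an isomorphism.

(iii) The submodule $\fj=[\bG,\fg]$ contains $[\fg,\fg]$. By Jacobson's formula the $p$-operation is additive modulo $[\fg,\fg]$, and it commutes with $\Ad$. Hence $\fj$ is a restricted ideal. It is therefore the Lie algebra of a subgroup $\bJ$ of the Frobenius kernel of $\bG$, and $\bJ$ is normal in $\bG$. The kernel of $\bG/\bJ\to\bG^{(p)}$ is the group of height one with Lie algebra $\fg/\fj$. It is non-trivial, and it is central because $\bG$ acts trivially on $\fg/\fj$. Transporting this cover by the inverse of the Frobenius automorphism of $k$ gives a cover of $\bG$.
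\end{proof}

\begin{proposition}\label{exists}
Every perfect algebraic group $\bH$ over $K$ has a centrally closed cover.
\end{proposition}

\begin{proof}
By Lemma \ref{towers}(i) and (ii), it suffices to bound the dimension of a cover $\bG\to\bH$. For this we may assume $K=k$. By Lemma \ref{towers}, we may replace $\bG$ by a cover of the same dimension with $[\bG,\fg]=\fg$.

Let $\fz$ be the Lie algebra of the kernel, and put $V=\fg/\fz\subseteq\fh$. These are $\bH$-modules, and $\fz$ is trivial. The module $\fg^*$ has no non-zero invariants. Hence the exact sequence $0\to V^*\to\fg^*\to\fz^*\to0$ embeds $\fz^*$ in $H^1(\bH,V^*)$. Let $\bB$ be a Borel subgroup of $\bH$. By \eqref{kempf},
\[
\dim\bG\le\dim\fh+\dim\fz\le\dim\bH+\sum_\chi\dim H^1(\bB,\chi),
\]
where $\chi$ runs over the weights of $\fh^*$ with multiplicity. The right-hand side depends only on $\bH$, and it is finite by Lemma \ref{finite}(i).
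\end{proof}

\begin{lemma}\label{closed}
Let $\bG$ be centrally closed over $K$.
\begin{itemize}
\item[(i)] $\bG$ remains centrally closed over an algebraic closure of $K$, and $[\bG,\fg]=\fg$.
\item[(ii)] Every finite-dimensional representation of $\wh\bG$ comes from one of $\bG$.
\item[(iii)] If $K=k$ and $\bB$ is a Borel subgroup, then $H^1(\bB,k)=H^2(\bB,k)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A cover over the algebraic closure is defined over a finite extension $L$ of $K$; write it as $\bG_1\to\bG_L$. Its map $\kappa$ corresponds to a morphism from $\bG\times\bG$ to the Weil restriction $\Res_{L/K}\bG_1$. Let $\bG_2$ be the smooth connected subgroup that this morphism generates.

The image of $\bG_2$ in $\Res_{L/K}\bG_L$ is $[\bG,\bG]=\bG$, and the kernel of $\bG_2\to\bG$ is central. So $[\bG_2,\bG_2]\to\bG$ is a cover, and hence an isomorphism. Its inverse gives a homomorphic section $\bG_L\to\bG_1$. As $\bG_1$ is perfect, the cover is trivial. The last claim now follows from Lemma \ref{towers}(iii).

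(ii) The graph of a representation on $V$ is a perfect formal subgroup of the completion of $\bG\times\GL(V)$. By Lemma \ref{chevalley} it is $\wh{\bG}'$ for some perfect group $\bG'$. The projection $\bG'\to\bG$ is \'etale, so its kernel is central. Hence it is an isomorphism.

(iii) We have $H^1(\bG,k)=0$ because $\bG$ is perfect. A central extension of $\bG$ by $\Ga$ is split by its derived subgroup, so $H^2(\bG,k)=0$. Now apply \eqref{kempf}.
\end{proof}

\subsection{Formal central extensions}\label{splitting}

We work over $k$ until Proposition \ref{lift}. Let $\bT$ be a torus. The formal group $\wh\bT$ is a union of finite diagonalizable group schemes, so its finite-dimensional representations are semisimple. Distinct characters of $\bT$ remain distinct on $\wh\bT$.

Let $q\colon P\to Q$ be a central extension of formal groups with smooth kernel $Z$. Suppose that $\wh\bT$ acts compatibly on $P$ and $Q$, and trivially on $Z$. By semisimplicity, coordinates on $Z$ lift to $\wh\bT$-invariant functions on $P$. Together with $q$, they give an equivariant isomorphism of formal schemes
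\begin{equation}\label{section}
P\cong Q\times Z .
\end{equation}
In particular $q$ has an equivariant section $\sigma$. The cocycle $\sigma(x)\sigma(y)\sigma(xy)^{-1}$ is a $\wh\bT$-invariant map $Q\times Q\to Z$.

We begin with the semisimple case, following Steinberg \cite{St}.

\begin{lemma}\label{steinberg}
Let $\bS$ be semisimple, and let $P\to\wh\bS$ be a central extension with smooth kernel $Z$. If $P$ is perfect, then $Z=1$.
\end{lemma}

\begin{proof}
It suffices to show that, when $\bS$ is simply connected, every central extension $P\to\wh\bS$ with smooth kernel splits. Indeed, pulling back to the simply connected cover then gives $\dim[P,P]\le\dim\bS$ in general.

Fix a maximal torus $\bT$, opposite maximal unipotent subgroups $\bU^\pm$ normalized by $\bT$, and an equivariant section $\sigma$. Let $C$ be the preimage of $\wh\bT$. By \eqref{section}, $\wh\bT$ acts trivially on $C$, so $C$ is commutative. Let $\bU$ be the unipotent radical of any Borel subgroup containing $\bT$. Its weights lie in an open half-space, so invariant functions on $\wh\bU\times\wh\bU$ are constant. Hence $\sigma$ is a homomorphism on $\wh\bU$. Every point of $P$ is uniquely of the form $\sigma(u^-)\,c\,\sigma(u^+)$, with $u^\pm\in\wh\bU^\pm$ and $c\in C$.

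For a simple root $\alpha$, let $x(u)$ and $y(v)$ be the images under $\sigma$ of the root elements for $\alpha$ and $-\alpha$. A computation in $\SL_2$ gives
\begin{equation}\label{sl2}
x(u)y(v)=y(v/\tau)\,c_\alpha\,x(u/\tau),\qquad \tau=1+uv,
\end{equation}
where $c_\alpha\in C$ lifts $\alpha^\vee(\tau)$. The map $(u,v)\mapsto c_\alpha$ is $\wh\bT$-invariant, so it is a function of $uv$; we write it as $c_\alpha(\tau)$. Expanding $x(u_1)x(u_2)y(v)=x(u_1+u_2)y(v)$ by \eqref{sl2} yields
\[
c_\alpha(\tau_1)c_\alpha(\tau_2)=c_\alpha(\tau_1\tau_2),\qquad \tau_2=1+u_2v,\quad\tau_1=1+u_1v/\tau_2 .
\]
This substitution is injective on power series in $\tau_1-1$ and $\tau_2-1$. So $c_\alpha\colon\hGm\to C$ is a homomorphism. The simple coroots form a basis of the cocharacters. Therefore the product $T'$ of the images of the $c_\alpha$ maps isomorphically onto $\wh\bT$, and $Y=\sigma(\wh\bU^-)\,T'\,\sigma(\wh\bU^+)$ maps isomorphically onto $\wh\bS$.

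Clearly $Y$ is stable under left multiplication by $y(v)$. It is also stable under $x(u)$. To see this, write $\bU^-=\bU'\bU_{-\alpha}$, where $\bU'$ is the product of the other negative root groups. Since $\bU_\alpha\ltimes\bU'$ is the unipotent radical of a Borel subgroup, $x(u)$ normalizes $\sigma(\wh\bU')$, and we can then apply \eqref{sl2}.

Thus the formal subgroup generated by the lifts of the $\wh\bU_{\pm\alpha}$, for all simple $\alpha$, lies in $Y$. It maps onto $\wh\bS$ by Lemma \ref{chevalley}(i), so it splits the extension.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}\label{soluble}
Let $\bB=\bT\ltimes\bU$ be smooth, connected and soluble, with $H^1(\bB,k)=H^2(\bB,k)=0$. Let $P\to\wh\bU$ be a central extension by $\hGa$, with a compatible action of $\wh\bT$ that is trivial on $\hGa$. Then there is a $\wh\bT$-equivariant homomorphic section $\wh\bU\to P$.
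\end{proposition}

\begin{proof}
\emph{Step 1: a graded group mapping onto $\bU$.} Realize $\bB$ by upper triangular matrices, with $\bT$ diagonal. For an integer $c\ge1$, consider the polynomial loops $\gamma\in\bU(k[s])$ such that
\[
\gamma(0)=1\qquad\text{and}\qquad\deg\gamma_{ij}\le c(j-i)\quad\text{for } i<j .
\]
They form a unipotent algebraic group $\bU^\flat$, which we give its reduced structure. The torus $\bT$ acts on it by conjugation. The group $\Gm$ acts by $\gamma(s)\mapsto\gamma(\lambda s)$, and the two actions commute. The second action grades $k[\bU^\flat]$, with generators of positive degree. In particular $\bU^\flat$ is connected.

Choose an isomorphism of varieties $\phi\colon\A^n\to\bU$ with $\phi(0)=1$. For large $c$, all the loops $s\mapsto\phi(sx)$ lie in $\bU^\flat$. So evaluation at $s=1$ is a surjection $\bU^\flat\to\bU$. Put
\[
\bB^\sharp=(\bT\ltimes\bU^\flat)_t=\bT\ltimes\bU^\sharp .
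\]
This group is generated by tori and is stable under $\Gm$. It maps onto $\bB_t=\bB$.

\emph{Step 2: an algebraic group over which $P$ splits.} The space $H^2(\bB^\sharp,k)$ is graded in positive degrees, and $F$ multiplies degrees by $p$. By Lemma \ref{finite}(ii) and induction on the degree, it is generated over $k[F]$ by the classes of finitely many homogeneous $\bT$-invariant cocycles $a_1,\dots,a_m$ on $\bU^\sharp$.

Pull $P$ back to $\wh\bU^\sharp$ and describe it by an invariant formal cocycle $h$, as in \eqref{section}. The ring of formal functions on $\bU^\sharp\times\bU^\sharp$ is the product of the graded pieces of the polynomial ring. So $h=\sum_{n\ge1}h_n$, where $h_n$ is an invariant polynomial cocycle of degree $n$. Write
\[
h_n=\sum_{p^j\deg a_i=n}c_{ij}\,a_i^{p^j}+\delta g_n ,
\]
where $\delta$ is the coboundary and $g_n\in k[\bU^\sharp]$ is invariant of degree $n$. Summing over $n$ gives
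\[
h=\sum_{i=1}^m\phi_i(a_i)+\delta g,\qquad \phi_i(z)=\sum_jc_{ij}z^{p^j},\quad g=\sum_ng_n .
\]
Let $\bU''$ be the central extension of $\bU^\sharp$ by $\Ga^m$ defined by $(a_1,\dots,a_m)$. On $\bU''$ each $a_i$ is the coboundary of an invariant function. The series $\phi_i$ are additive, so the same is true of $h$ on $\wh\bU''$.

Put $\bB'=(\bT\ltimes\bU'')_t=\bT\ltimes\bU'$. We have obtained a group $\bB'$ generated by tori, a surjection $\bB'\to\bB$ with kernel $\bM\le\bU'$, and an equivariant homomorphism $\ell\colon\wh\bU'\to P$ lifting $\wh\bU'\to\wh\bU$.

\emph{Step 3: descent to $\bU$.} It remains to show that the restriction $\chi\colon\wh\bM\to\hGa$ of $\ell$ is zero. It is invariant under $\wh\bB'$, and hence under $\bB'$ by density.

Let $\bM^0$ be the identity component of $\bM$, let $\bM_{\rm s}=(\bM^0)_{\rm red}$, and let $\bM_r$ be the $r$-th Frobenius kernel of $\bM$. All three are normal in $\bB'$. Take $r$ so large that $\bM^0=\bM_{\rm s}\bM_r$. Put
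\[
\bJ=[\bM_{\rm s},\bB']\cdot\ker(\chi|_{\bM_r}).
\]
This is a normal subgroup of $\bB'$. By Lemma \ref{chevalley}(i) and invariance, $\chi$ kills $\wh\bJ$. Moreover $\bM^0/\bJ$ is central in $\bB'/\bJ$: for $\bM_{\rm s}$ this holds by construction, and for $\bM_r$ it follows from the invariance of $\chi$.

For $m\in\bM(k)$, the map $b\mapsto[m,b]$ sends $\bB'$ into $\bM^0$. Modulo $\bJ$ it is a homomorphism to a unipotent group. It is therefore trivial, since $\bB'$ is generated by tori. So all of $\bM/\bJ$ is central.

Suppose that $\bM\ne\bJ$. Then the unipotent group $\bM/\bJ$ has a non-zero homomorphism to $\Ga$. Push out the central extension $\bB'/\bJ\to\bB$ along it. The resulting extension of $\bB$ by $\Ga$ has a section as a scheme, since $\bB$ is affine, and it splits because $H^2(\bB,k)=0$. So the homomorphism extends to $\bB'/\bJ$. This is impossible for a group generated by tori. Hence $\bM=\bJ$ and $\chi=0$, and $\ell$ factors through $\wh\bU'/\wh\bM=\wh\bU$.
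\end{proof}

\begin{proposition}\label{rigid}
Let $\bG$ be centrally closed over $k$. Every central extension $q\colon P\to\wh\bG$ with $P$ a perfect formal group is an isomorphism.
\end{proposition}

\begin{proof}
By \eqref{trivialcoker} and Lemma \ref{closed}(i), $dq$ is surjective. So $Z=\ker q$ is smooth. Assume that $Z\ne1$.

A smooth commutative formal group killed by $p$ is a power of $\hGa$, by Dieudonn\'e theory \cite[III.9]{De}. We apply this to $Z/pZ$. After passing to a quotient of $P$, we may thus assume that either $Z=\hGa$ or multiplication by $p$ is surjective on $Z$.

Let $\bN$ be the unipotent radical of $\bG$, so that $\bS=\bG/\bN$ is semisimple. Put $N=q^{-1}(\wh\bN)$. We shall construct a surjective homomorphism $r\colon N\to Z$ that is invariant under conjugation by $P$. Then $P/\ker r$ is a perfect central extension of $\wh\bS$ by $Z$, contradicting Lemma \ref{steinberg}.

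Suppose first that $Z=\hGa$. Let $\bB=\bT\ltimes\bU$ be a Borel subgroup. By Lemma \ref{closed}(iii) and Proposition \ref{soluble}, the group $q^{-1}(\wh\bU)$ is equivariantly isomorphic to $\wh\bU\times Z$. Let $r$ be the restriction to $N$ of the projection onto $Z$. It is surjective and $\wh\bB$-invariant.

Now regard $r$ as an element of the local ring $(\cO_N,\fn)$. By Lemma \ref{closed}(ii), each $\cO_N/\fn^n$ is a rational $\bG$-module. The image of $r$ in it is fixed by $\bB$ by density, and hence by $\bG$ by \eqref{kempf}. So $r$ is invariant.

Suppose now that multiplication by $p$ is surjective on $Z$. There are integers $b$ and $c$ such that, for every finite local algebra $A$, the group $N(A)$ is nilpotent of class at most $c$ and $N(A)/Z(A)$ has exponent dividing $p^b$. All lower central factors of $N(A)$ after the first have exponent dividing $p^b$. So its derived subgroup has exponent dividing $p^{bc}$.

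Choose $a\ge b$ such that $p^{bc}$ divides $\binom{p^a}{i}$ for $2\le i\le c$. By the Hall--Petresco formula, $r(x)=x^{p^a}$ is a homomorphism $N\to Z$. It commutes with conjugation, and its restriction to $Z$ is already surjective.
\end{proof}

We return to an arbitrary field $K$.

\begin{proposition}\label{lift}
Let $\bG$ be centrally closed over $K$, and let $q\colon P\to Q$ be a central extension of formal groups. Every homomorphism $f\colon\wh\bG\to Q$ lifts uniquely to a homomorphism $\pi\colon\wh\bG\to P$.
\end{proposition}

\begin{proof}
Any lift satisfies
\begin{equation}\label{comm}
\pi([g,h])=\kappa(f(g),f(h)).
\end{equation}
Since $\wh\bG$ is perfect, this gives uniqueness.

Let $P'\le P\times\wh\bG$ be the formal group generated by $w(g,h)=\bigl(\kappa(f(g),f(h)),[g,h]\bigr)$. It lies in the fibre product $P\times_Q\wh\bG$ and maps onto $\wh\bG$. So it is a central extension of $\wh\bG$. Its commutator map factors as the surjection onto $\wh\bG\times\wh\bG$ followed by $w$, so $P'$ is perfect. By Lemma \ref{closed}(i) and Proposition \ref{rigid}, the map $P'\to\wh\bG$ is an isomorphism over an algebraic closure of $K$, and hence over $K$. Thus $P'$ is the graph of a lift.
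\end{proof}

\subsection{Convergence}

In this subsection $K$ is a complete discretely valued field. The ring $K\{x\}$ of convergent series is Noetherian and local, with completion $K[[x]]$.

Let $\Phi$ be a convergent map from the formal affine space with coordinates $s$ to the one with coordinates $x$. Call $\Phi$ \emph{finite} if its fibre over the origin is Artinian. In that case $K\{s\}$ is a finite $K\{x\}$-module, by the Weierstrass theorems \cite{GR}. Completion is exact and faithful on finite modules. Applying this to the kernel and cokernel of $K\{x\}\to K\{s\}$ gives two facts.
\begin{itemize}
\item[(a)] The kernel of $\Phi^*\colon K[[x]]\to K[[s]]$ is generated by convergent series.
\item[(b)] If this kernel is zero and $h\circ\Phi$ is convergent, then $h$ is convergent.
\end{itemize}

\begin{lemma}\label{convergence}
Let $P$ be a convergent formal group, and let $w\colon X\to P$ be a convergent map.
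\begin{itemize}
\item[(i)] The subgroup $\langle w\rangle$ is defined by convergent equations.
\item[(ii)] Suppose that $\langle w\rangle=P$, and let $\pi$ be a homomorphism from $P$ to a convergent formal group. If $\pi\circ w$ is convergent, so is $\pi$.
\item[(iii)] If $\rho\colon E\to P$ is a convergent central extension of convergent formal groups, then $\kappa\colon P\times P\to E$ is convergent.
\end{itemize}
\end{lemma}

\begin{proof}
Put $Q=\langle w\rangle$ and $e=\dim Q$. Choose $n$ such that $W=w_n$ is injective on $\cO_Q$. We construct lines $\gamma_1,\dots,\gamma_e$ through the origin of $X^{2n}$ such that each map
\[
\Phi_i(s_1,\dots,s_i)=W(\gamma_1(s_1))\cdots W(\gamma_i(s_i))
\]
is finite.

Suppose that $\Phi_i$ has been constructed, with $0\le i<e$. By dimension, some non-zero $h\in\cO_Q$ satisfies $h\circ\Phi_i=0$. The series $h(W(x)^{-1})$ is non-zero. As $K$ is infinite, it is non-zero on some line $\gamma_{i+1}$. On the fibre of $\Phi_{i+1}$ we have $\Phi_i=W(\gamma_{i+1}(s_{i+1}))^{-1}$. Applying $h$ shows that a non-zero series in $s_{i+1}$ vanishes there, so $s_{i+1}$ is nilpotent on the fibre. Modulo $s_{i+1}$, this fibre is that of $\Phi_i$. Hence it is Artinian.

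The map $\Phi=\Phi_e$ is convergent and finite. It is injective on $\cO_Q$, which is a domain of dimension $e$. Now (i) follows from (a). In (ii), $\pi\circ\Phi$ is a product of convergent maps, so (b) applies. For (iii), take $w=\rho$. Then $\Phi=\rho\circ\theta$ for a convergent map $\theta$ into $E$. So $\kappa(\Phi(s),\Phi(s'))=[\theta(s),\theta(s')]$ is convergent, and we apply (b) to $\Phi\times\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formal}]
Let $K$ be arbitrary for the moment, and let $\fn$ be the maximal ideal of $\cO_E$. Conjugation gives representations $\rho_n$ of $E$ on $\cO_E/\fn^n$. Their kernels decrease, and their intersection is the centre of $E$. Since $\cO_E$ is Noetherian, the kernel of some $\rho=\rho_n$ is the centre. The image of $\rho$ is a perfect formal group. By Lemma \ref{chevalley}(ii), it equals $\wh\bH$ for a perfect algebraic group $\bH$. So $\rho\colon E\to\wh\bH$ is a central extension.

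Let $f\colon\bG\to\bH$ be a centrally closed cover, as given by Proposition \ref{exists}. By Proposition \ref{lift} there is $\pi\colon\wh\bG\to E$ with $\rho\circ\pi=f$. By \eqref{comm}, its image contains $[E,E]=E$. Its kernel lies in $\ker f$, so it is central.

Given two pairs $(\bG_i,\pi_i)$, Proposition \ref{lift} provides unique homomorphisms over $E$ between $\wh\bG_1$ and $\wh\bG_2$, in both directions. They are mutually inverse by uniqueness, and algebraic by Lemma \ref{closed}(ii).

Finally, suppose that $E$ is convergent. The matrix entries of $\rho(x)$ are Taylor coefficients in $y$ of convergent functions of $(x,y)$, so $\rho$ is convergent. By Lemma \ref{convergence}(iii), so is $\kappa$. Then \eqref{comm} and Lemma \ref{convergence}(ii) show that $\pi$ is convergent.
\end{proof}

\subsection{From formal groups to compact groups}

We return to the notation of Subsection \ref{standard}.

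\begin{lemma}\label{perfect}
If the $R$-standard group $S$ is finitely generated, then its formal group $E$ is perfect.
\end{lemma}

\begin{proof}
Suppose that $D=[E,E]\ne E$. By Lemma \ref{convergence}(i), $D$ is a coordinate subspace in suitable convergent coordinates. Let $Y$ be a complementary subspace. Multiplication $D\times Y\to E$ is a convergent isomorphism. Hence the commutative formal group $E/D\cong Y$ and the quotient map $\psi\colon E\to Y$ are convergent, and $d\psi\ne0$.

Let $Y_j$ be the set of $K$-points of $Y$ whose coordinates have valuation at least $j$. There is a constant $c$ such that, for all large $j$, the set $Y_j$ is a group whose law is addition modulo $\varpi^{2j-c}$. In particular $Y_j/Y_{2j-c}$ has exponent $p$.

On some open subgroup $S'$ of $S$, the map $\psi$ is a continuous homomorphism into one of these groups. The image $\psi(S')$ is a finitely generated abelian pro-$p$ group, so all its closed subgroups are generated by a bounded number of elements. Hence the image of $\psi(S')\cap Y_j$ in $Y_j/Y_{2j-c}$ has order bounded independently of $j$.

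Choose $0\ne a\in\fm$ and a standard basis vector $\mathbf e\in R^d$ with $d\psi(\mathbf e)\ne0$. For large $l$, the point $a^l\mathbf e$ lies in $S'$, and $\psi(a^l\mathbf e)$ has valuation $l\,v(a)+c'$ for a constant $c'$. The number of these valuations in the interval $[j,2j-c)$ tends to infinity with $j$. They give distinct elements of $Y_j/Y_{2j-c}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be an open $R$-standard subgroup of $G$, with formal group $E$. By Lemma \ref{perfect}, Theorem \ref{formal} applies. We keep the convergent maps
\[
\wh\bG\xrightarrow{\ \pi\ }E\xrightarrow{\ \rho\ }\wh\bH,\qquad\rho\circ\pi=f,
\]
from its proof. The map $\pi$ need not be a submersion, so we lift points by means of commutators and powers.

Over an algebraic closure, $\bG$ is an extension of a semisimple group by a unipotent group. Hence the central subgroup $\ker f$ is killed by some integer $\nu\ge1$. So $g\mapsto g^\nu$ factors through a morphism $\epsilon\colon\bH\to\bG$. Let $\kappa_\bG\colon\bH\times\bH\to\bG$ be the factorization of the commutator map. Then
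\begin{equation}\label{lifts}
\pi\bigl(\epsilon(\rho(x))\bigr)=x^\nu,\qquad\pi\bigl(\kappa_\bG(\rho(x),\rho(y))\bigr)=[x,y].
\end{equation}
Indeed, both identities are clear after substituting $x=\pi(g)$ and $y=\pi(h)$, and $\pi$ is surjective.

Embed $\bG$ in $\GL_n$ and put $\Omega=\bG(K)\cap(1+\varpi^j\Mat_n(\cO_K))$. For large $j$, the series $\pi$ defines a continuous homomorphism from $\Omega$ to the group $(\varpi\cO_K)^d$ with the law of $S$, and $\rho\circ\pi=f$ holds on $\Omega$. The kernel of this homomorphism is therefore central and killed by $\nu$.

Choose an open subgroup $S_1\le S$ such that, for all $x,y\in S_1$, the arguments of $\pi$ in \eqref{lifts} lie in $\Omega$ and the two identities hold. Let $S_2$ be the closed subgroup generated by the $\nu$-th powers and the commutators of $S_1$. It is open, because $S_1$ is finitely generated. Being a finitely generated pro-$p$ group, $S_2$ is generated by finitely many of these powers and commutators. Let $\Gamma\le\Omega$ be the closed subgroup generated by their lifts. By Lemma \ref{Rlinear}, $\Gamma$ is an $R$-linear pro-$p$ group. It is compact, so $\pi(\Gamma)=S_2$. This proves (i).

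For (ii), let $C$ be the kernel of $\Gamma\to S_2$. As $C$ is central, there is an exact sequence
\[
H^1(\Gamma,\F_p)\longrightarrow\Hom(C,\F_p)\longrightarrow H^2(S_2,\F_p).
\]
The outer terms are finite, since $\Gamma$ is finitely generated and $S_2$ is finitely presented. So the abelian pro-$p$ group $C$ is finitely generated. It has finite exponent, hence it is finite. An open subgroup of $\Gamma$ that meets $C$ trivially is then isomorphic to an open subgroup of $G$. Therefore $G$ is $R$-linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first show that, for $\bG$ centrally closed, every compact open subgroup $\Omega$ of $\bG(K)$ is finitely generated. We may assume that $\Omega$ is pro-$p$. It is Zariski dense in $\bG$, so by Lemma \ref{closed}(i) there are $g_1,\dots,g_m\in\Omega$ with $\fg=\sum_i(\Ad g_i-1)\fg$. The map
\[
(x_1,\dots,x_m)\longmapsto[g_1,x_1]\cdots[g_m,x_m]
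\]
is then a submersion at the identity. Hence the Frattini subgroup of $\Omega$ is open, and $\Omega$ is finitely generated. This gives the ``if'' part.

Conversely, let $G$ be finitely generated, and take $\Omega$ as in the previous proof. Now $\Omega$ is compact and $S$ is open in $K^d$. So for large $j$, the map $\pi$ is an analytic homomorphism $\Omega\to S$. Its kernel is central of finite exponent, and its image contains the open subgroup $S_2$.

If $G$ is finitely presented, the exact sequence above, applied to $\Omega\to\pi(\Omega)$, shows that the kernel is finite. After shrinking $\Omega$, it is trivial.
\end{proof}

Theorem \ref{formal} also gives a linearity criterion that does not involve presentations.

\begin{corollary}\label{criterion}
Let $S$ be a finitely generated $R$-standard group with formal group $E$, and let $\pi\colon\wh\bG\to E$ be as in Theorem \ref{formal}. Then $E$ has a faithful finite-dimensional representation if and only if $\ker\pi$ is the completion of an algebraic subgroup of $\bG$. In that case $S$ is $R$-linear. The condition holds, in particular, if $\fe=\Lie E$ is perfect and $H^2(\fe,K)=0$.
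\end{corollary}

\begin{proof}
If $\tau$ is a faithful representation of $E$, then $\tau\circ\pi$ is algebraic by Lemma \ref{closed}(ii), and so is its kernel.

Conversely, suppose that $\ker\pi=\wh\bM$. We may take $\bM$ to be the Zariski closure of $\ker\pi$, so that it is central. Then $\pi$ induces an isomorphism from the completion of $\bG/\bM$ to $E$, and this is convergent by Lemma \ref{convergence}(ii). Its inverse gives a faithful convergent representation of $E$. This embeds an open subgroup of $S$ in some $1+\varpi\Mat_n(\cO_K)$, and Lemma \ref{Rlinear} applies.

Finally, suppose that $\fe$ is perfect. By \eqref{trivialcoker}, $d\pi$ is surjective. Its kernel $\fz$ is a trivial $\bG$-module, and $\fg=[\fg,\fg]+\fz$. So $\bG$ acts trivially on $\fg/[\fg,\fg]$, and $\fg$ is perfect by Lemma \ref{closed}(i). If $H^2(\fe,K)=0$, the central extension $\fg\to\fe$ splits. Hence $\fz=0$ and $\pi$ is an isomorphism.
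\end{proof}

\begin{remark}\label{example}
A perfect formal group need not be the completion of a linear algebraic group. For $p$ odd, let $\bG_0$ be the semidirect product of $\SL_2$ and the three-dimensional Heisenberg group. It is perfect, and it has a central subgroup $\Ga$. There are uncountably many additive power series over $\F_p$, so we can choose a transcendental one, $\phi$. Let $E$ be the quotient of $\wh\bG_0\times\wh\bG_0$ by the graph of $\phi$ in $\hGa\times\hGa$. The map $\pi$ factors through $\wh\bG_0\times\wh\bG_0$, and $\ker\pi$ maps onto this graph. Hence $\ker\pi$ is not algebraic, and $E$ has no faithful representation.
\end{remark}

Finitely presented groups do exist in Krull dimension one. For instance, $\SL_n(\F_q[[t]])$ is finitely presented for $n\ge3$ and $q\ge4$ \cite{CLR}. We know of no infinite example in higher Krull dimension, where the main content of our results is Theorem \ref{main}(i) and Corollary \ref{criterion}.

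\begin{question}
Does an infinite finitely presented compact $R$-analytic group exist when $R$ has Krull dimension at least two? Which centrally closed groups over $\F_q((t))$ have finitely presented compact open subgroups?
\end{question}

\end{document}
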